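\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}{Corollary}

\newcommand{\bu}{\mathbf{u}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\np}{\nabla^{\bot}}
\newcommand{\eps}{\epsilon}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ree}{Re}
\DeclareMathOperator{\Imm}{Im}

\begin{document}

\title{Analytic 2D Euler flows with infinitely many unstable eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} The unstable spectrum of the linearized 2D Euler operator is discrete, and it is known to be finite for several classes of steady flows. We show that finiteness holds neither for analytic flows nor for generic ones. Every smooth, bounded, convex domain other than a disc carries an open set of steady flows, containing real-analytic flows, each of which has infinitely many unstable eigenvalues. The eigenvalues converge geometrically to a point determined by a single streamline.
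\end{abstract}

\maketitle

\section{Introduction}
An ideal fluid in a smooth, bounded, simply connected domain $D \subset \mathbb{R}^2$ is described by a stream function $\psi$ that vanishes on $\partial D$. The velocity is $\bu = \np \psi = (-\partial_2 \psi, \partial_1 \psi)$, and the vorticity $\omega = \Delta \psi$ satisfies the Euler equation
\begin{align*}
	\frac{\partial \omega}{\partial t} + \bu \cdot \nabla \omega = 0.
\end{align*}
Linearizing at a steady solution gives $\partial_t w = L_\psi w$, where
\begin{align*}
	L_\psi w = -\bu \cdot \nabla w - (\np \Delta^{-1} w) \cdot \nabla \omega
\end{align*}
and $\Delta^{-1}$ is the inverse of the Dirichlet Laplacian.

On $L^2(D)$ this is a compact perturbation of a skew-adjoint operator. Its essential spectrum lies on the imaginary axis and has been computed in \cite{SL05,C14}. The spectrum in the open right half-plane consists of isolated eigenvalues of finite multiplicity, which are called unstable. This leaves open the question of whether the number of unstable eigenvalues is finite. In the smooth category one may try to defeat finiteness by packing the domain with ever smaller unstable vortices. Such a flow is not analytic, and there is no reason for the effect to survive a perturbation. The substantial question is therefore whether the unstable spectrum is finite for analytic flows, or for generic flows.

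The results known to us are affirmative. Howard \cite{H64} bounded the number of unstable modes of a monotone shear flow, at a given wave number, in terms of its inflection points. For a single Fourier mode on the torus, finiteness was proved in \cite{LLS04}, and an exact count for a particular shear flow appears in \cite{DM21}. The number grows without bound as the torus is elongated \cite{BN10}, but it is finite on each torus. Without symmetry, the index theory of Lin and Zeng \cite{LZ22} gives finiteness when $\omega = F(\psi)$ and $F'$ does not vanish; see also \cite{CCDV26} for the Taylor--Green vortex. The closest result in the other direction concerns rotating fluids. Lin, Wei, Zhang and Zhu \cite{LWZZ22} showed that a shear flow on the $\beta$-plane can have infinitely many \emph{neutral} modes, with real wave speeds accumulating at an extreme value of the velocity.

In this paper we answer the question negatively, for both analytic and generic flows. The examples have no Coriolis force, and their streamlines are nested closed curves around a single nondegenerate stagnation point.

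Let $\psi_0$ be the flow of constant vorticity, so $\Delta \psi_0 = 1$ in $D$ and $\psi_0 = 0$ on $\partial D$. Throughout the paper we assume that
\begin{align}
	\text{$D$ is not a disc, and $\psi_0$ has just one critical point, which is nondegenerate.} \tag{H} \label{hyp}
\end{align}
This holds for every smooth, bounded, convex domain other than a disc (see Section \ref{sec:def}). We let $\mathcal{S}$ denote the set of steady stream functions $\psi \in C^\infty(\bar{D})$ that vanish on $\partial D$, with the topology of $C^4(\bar{D})$. When the level sets of $\psi$ are closed curves, we write $\omega = F(\psi)$ and let $T(h)$ be the period of the streamline $\{\psi = h\}$.

\begin{theorem} If $D$ satisfies (\ref{hyp}), there is a nonempty open set $\mathcal{N} \subset \mathcal{S}$ with the following properties.
\begin{enumerate}
	\item For every $\psi \in \mathcal{N}$, the operator $L_\psi$ has infinitely many unstable eigenvalues, with smooth eigenfunctions. More precisely, there are a level $h_c$ with $T'(h_c) = 0 \neq T''(h_c)$, an integer $k \geq 1$ and a constant $C$ such that, for every large $n$, some eigenvalue $\lambda_n$ satisfies
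	\begin{align}
		C^{-1} e^{-2\pi n/\tau} \leq \Ree \lambda_n \leq \left| \lambda_n + \frac{2\pi i k}{T(h_c)} \right| \leq C e^{-2\pi n/\tau}, \label{rate}
	\end{align}
	where $\tau > 0$ is given by
	\begin{align}
		\tau^2 = \frac{2F'(h_c)}{T''(h_c)} \oint_{\psi = h_c} \frac{d\ell}{|\bu|^3} - \frac14. \label{tau}
	\end{align}
	\item The set $\mathcal{N}$ contains solutions of $\Delta \psi = F(\psi)$ with $F$ a polynomial. These are real-analytic in $D$, and in $\bar{D}$ if $\partial D$ is analytic.
\end{enumerate}
For any $q < \infty$, the set $\mathcal{N}$ can be chosen within an arbitrarily small $W^{2,q}$ neighborhood of $\psi_0$.
\label{thm:main}
\end{theorem}

The mechanism is as follows. Near a streamline with $T' = 0$, the eigenvalue problem is approximately
\begin{align*}
	f'' + \frac{\beta - T''}{T - S} f = 0,
\end{align*}
where $S$ is the spectral parameter and $\beta$ is a geometric quantity, defined in (\ref{beta}) below. This is the long-wave form of the Rayleigh--Kuo equation \cite{K49} for a rotating fluid. For a circular flow $\beta = 0$, and the right-hand side of (\ref{tau}) equals $-9/4$. If $\beta \neq 0$, we can make it positive. The streamline then traps infinitely many waves, as in \cite{LWZZ22}, with the geometric spacing familiar from the inverse-square potential \cite{C50}. A nearby resonant streamline, on which $F'$ has the opposite sign, amplifies these waves. This amplification is known in the physical literature as over-reflection \cite{LT78}.

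One consequence is that linear inviscid damping, of the kind proved in \cite{WZZ19,DJ26}, cannot be recovered for these flows by discarding finitely many modes.

\begin{cor} If $\psi \in \mathcal{N}$, then every subspace of finite codimension in $L^2(D)$ contains a smooth initial vorticity for which the linearized velocity grows exponentially.
\end{cor}

Indeed, such a subspace contains a nonzero finite sum of unstable eigenfunctions.


\section{Definitions and notation}
\label{sec:def}
We say that $\psi \in \mathcal{S}$ is a \emph{single cell} if it has exactly one critical point in $\bar{D}$, and this is a nondegenerate minimum. For convex $D$, Makar-Limanov \cite{M71} showed that
\begin{align*}
	(\np \psi_0)^{t} D^2 \psi_0 \, \np \psi_0 - 2 \psi_0 \det D^2 \psi_0
\end{align*}
is superharmonic. On $\partial D$ it is the curvature times $|\nabla \psi_0|^3$, so it is positive in $D$. Every critical point of $\psi_0$ is therefore a nondegenerate minimum, and there is only one by the Poincar\'e--Hopf theorem. Thus $\psi_0$ is a single cell in every convex domain.

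For a single cell with minimum value $m$, the level sets $\Gamma_h = \{\psi = h\}$, $m < h \leq 0$, are closed curves, and $\omega = F(\psi)$. We write $\Omega = 2\pi/T$ for the frequency. The following facts are standard consequences of the Morse lemma and the implicit function theorem. The functions $F$ and $T$ are smooth on $[m,0]$, and in a smooth family of flows $T$ is a smooth function of $h-m$ and the parameter. Single cells form an open subset of $\mathcal{S}$, on which $T \circ \psi$ and $F' \circ \psi$ vary continuously in $C(\bar{D})$. On compact subintervals of $(m,0]$, the function $F$ varies continuously in $C^2$, and $T$ in $C^3$.

Let $\rho = 1/|\nabla \psi|$, let $\kappa = \dv (\rho \nabla \psi)$ be the curvature of the streamlines, and let $\ell$ denote arc length. With all integrals taken over $\Gamma_h$, we have $T = \oint \rho \, d\ell$, and we define
\begin{align*}
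	N(h) &= \oint \rho^3 \, d\ell, \qquad \varpi(h) = \frac{2}{N} \oint \kappa \rho^2 \, d\ell, \\
	P(h,a) &= \oint \left[ (2\kappa - a\rho)(2\kappa - 3a\rho)\rho^3 + 4 \rho \rho_\ell^2 \right] d\ell.
\end{align*}

\begin{lemma} The period function satisfies
\begin{align}
	T' = N(\varpi - F), \qquad T'' = P(h,F(h)) - N F'. \label{period}
\end{align}
\end{lemma}

\begin{proof} As $h$ increases, $\Gamma_h$ moves with normal speed $\rho$. Along the normal trajectories we thus have
\begin{align*}
	\partial_h (d\ell) = \kappa \rho \, d\ell, \qquad \partial_h \kappa = -\rho_{\ell\ell} - \kappa^2 \rho, \qquad \partial_h \rho = \kappa \rho^2 - F \rho^3,
\end{align*}
where the last identity is a restatement of $\Delta \psi = F$. It follows that $T' = \oint (2\kappa \rho^2 - F\rho^3) \, d\ell$. Similarly, after one integration by parts,
\begin{align*}
	N' = \oint (4\kappa \rho^4 - 3F\rho^5) \, d\ell, \qquad (N\varpi)' = \oint (4\rho \rho_\ell^2 + 4\kappa^2 \rho^3 - 4F\kappa \rho^4) \, d\ell.
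\end{align*}
Substituting in $T'' = (N\varpi)' - FN' - F'N$ gives the result.
\end{proof}

Thus $\varpi$ is the value of the vorticity for which $T' = 0$, and on a streamline where this occurs we have $NF' = \beta - T''$, with
\begin{align}
	\beta(h) := P(h, \varpi(h)). \label{beta}
\end{align}
Note that $\beta(h)$ is defined for any regular level curve, and depends only on the curve and the speed along it.

On each streamline we use the angle $\theta = \Omega(h) t$, where $t$ is the travel time from a fixed gradient line of $\psi$. Then $dx = (T/2\pi) \, dh \, d\theta$. We write $\phi_j(h) = \frac{1}{2\pi} \int_0^{2\pi} \phi e^{-ij\theta} d\theta$ for the Fourier coefficients of a function $\phi$. By the direct integral decomposition of Cox \cite[Section 4]{C14}, the self-adjoint operator $A = -i \bu \cdot \nabla$ acts on $\phi_j(h)$ as multiplication by $j\Omega(h)$.

Let $H = H^1_0(D)$, with norm $\|\phi\| = \|\nabla \phi\|_{L^2}$. For nonreal $z$ we define
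\begin{align}
	M_z[\phi,\varphi] = \int_D \nabla \phi \cdot \nabla \bar{\varphi} \, dx + \sum_{j \in \mathbb{Z}} \int_m^0 F' \frac{j\Omega}{j\Omega - z} \phi_j \bar{\varphi}_j \, T \, dh. \label{form}
\end{align}
This is the form of Lin's dispersion operator \cite{L04,LV18}, and the next lemma is a version of his characterization of eigenvalues.

\begin{lemma} If $0 \neq \phi \in H$ and $M_z[\phi,\cdot] = 0$, then $-iz$ is an eigenvalue of $L_\psi$, with a smooth eigenfunction.
\label{lem:disp}
\end{lemma}

\begin{proof} The hypothesis says that $w := \Delta \phi$ equals $F'(\psi) A(A-z)^{-1} \phi$. Since $F'(\psi)$ commutes with $A$ and $\phi$ is in the domain of $A$, we obtain $A(w - F'(\psi)\phi) = zw$. This is the equation $L_\psi w = -izw$.

The smooth field $\bu/\Omega(\psi)$ has a periodic flow, so the derivatives of the flow of $\bu$ grow at most polynomially in time. Hence $(A-z)^{-1}$ preserves each Sobolev space $H^n(D)$, $n \in \mathbb{N}$. Elliptic regularity for $\Delta \phi = F'(\psi)(\phi + z(A-z)^{-1}\phi)$ then shows that $\phi$ is smooth.
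\end{proof}

Finally, for a function $f$ on an interval we write
\begin{align*}
	|f|_* = \sup |f| + \int |f'|.
\end{align*}
This norm is submultiplicative and invariant under rescaling of the interval.


\section{A one-dimensional problem}
\label{sec:ode}
In this section we find a Rayleigh--Kuo problem with infinitely many nonreal eigenvalues. We must also show that all but finitely many of them persist under a perturbation of fixed size.

Let $y_1 = 3/4$. Fix a smooth function $U^0$ on $[-1,1]$ that equals $y^2/4$ near $0$, is positive on $[-1,1/2] \setminus \{0\}$, and equals $\frac12 (y-y_1)^2 - (y-y_1)$ on $[1/2,1]$. Fix a cutoff $\chi$, supported in $(1/2,1)$ and equal to $1$ near $y_1$. For small $\nu \geq 0$ we set
\begin{align*}
	U_* = U^0 + \tfrac{\nu}{2} \chi(y) (y-y_1)^2, \qquad b_* = 1 - U_*''.
\end{align*}
The only zeros of $U_*$ are $0$ and $y_1$, and we have $U_*'(y_1) = -1$ and $b_*(y_1) = -\nu$.

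Let $I = [-1-\delta, 1+\delta]$, with end layers $I_- = [-1-\delta,-1]$ and $I_+ = [1,1+\delta]$. We say that smooth real functions $(p,U,b)$ on $I$ are \emph{$\eta$-admissible} if
\begin{enumerate}
	\item $\|p-1\|_{C^{1/2}} + \|U - U_*\|_{C^{2,1/2}} + \|b - b_*\|_{C^{1/2}} < \eta$ on $[-1,1]$;
	\item $|p-1| + |U - U_*(\pm 1)| < \eta$ on $I_\pm$, and the numbers $\mu_\pm = \int_{I_\pm} b$ satisfy
	\begin{align*}
		\int_{I_\pm} |b| < 2|\mu_\pm|, \qquad \frac{1}{\eta} < |\mu_\pm| < \frac{\eta}{\delta}.
	\end{align*}
\end{enumerate}
The second condition will make the end layers act as Dirichlet conditions at $\pm 1$. For small $\eta$ the function $U$ has a unique critical point $y_0$ near $0$, and we define
\begin{align}
	c_0 = U(y_0), \qquad \gamma = \frac{2b}{pU''}(y_0), \qquad \tau = \sqrt{\gamma - 1/4}. \label{gamma}
\end{align}
As $\eta \to 0$ we have $\gamma \to 2$ and $\tau \to \tau_* := \sqrt{7}/2$. For nonreal $c$, and $f,g \in H^1(I)$, let
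\begin{align*}
	\mathfrak{a}_c[f,g] = \int_I \left( p f' \bar{g}' - \frac{b}{U-c} f \bar{g} \right) dy.
\end{align*}

\begin{prop} There exist $\nu > 0$ and $\eta_0 > 0$ for which the following holds. Let $(p,U,b)$ be $\eta_0$-admissible. Let $\mathfrak{r}_c$ be sesquilinear forms on $H^1(I)$, defined and holomorphic for nonreal $c$ near $c_0$, with $|\mathfrak{r}_c[f,g]| \leq \eta_0 |f|_* |g|_*$. Then for each large $n$ and each choice of sign, $\mathfrak{a}_c + \mathfrak{r}_c$ has a nontrivial kernel at some $c = c_n$ with
\begin{align*}
	C^{-1} e^{-2\pi n/\tau} \leq \pm \Imm c_n \leq |c_n - c_0| \leq C e^{-2\pi n/\tau}.
\end{align*}
\label{prop:ode}
\end{prop}

The proof rests on two lemmas about the equation
\begin{align}
	(pf')' + \frac{b}{U-c} f = 0. \label{ode}
\end{align}
Let $f_L$ be the solution with $(f,f') = (U_*(-1)/\mu_-, 0)$ at the left endpoint of $I$, and $f_R$ the solution with $(f,f') = (U_*(1)/\mu_+, 0)$ at the right endpoint. The form $\mathfrak{a}_c$ has a kernel precisely when the Wronskian $W(c) = p(f_L f_R' - f_L' f_R)$ vanishes.

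We first describe the limiting objects. Near $y_1$ we use a quasi-derivative, as in \cite{SS99}. If $Q' = b/(U-c)$ and $f^{[1]} = pf' + Qf$, then (\ref{ode}) is equivalent to
\begin{align}
	p f' = f^{[1]} - Qf, \qquad p \, (f^{[1]})' = Q(f^{[1]} - Qf). \label{system}
\end{align}
This system has integrable coefficients whenever $Q \in L^2$. Taking $p = 1$ and
\begin{align*}
	Q_* = \nu \log(U_* - i0) + \int_{y_1}^y \frac{b_* - \nu U_*'}{U_*} \, dy,
\end{align*}
it defines the solutions of $f'' + b_* f/(U_* - i0) = 0$ across $y_1$. Let $f_L^*$ be the solution of this equation on $[-1,0)$ with $(f,f')(-1) = (0,-1)$, and $f_R^*$ the solution on $(0,1]$ with $(f,f')(1) = (0,1)$. Near $0$ the equation is $f'' + 2f/y^2 = 0$, so there
\begin{align*}
	f_L^* = d_0 e_+ + \bar{d}_0 e_-, \qquad f_R^* = d_+ e_+ + d_- e_-, \qquad e_\pm = |y|^{1/2 \pm i\tau_*},
\end{align*}
with $d_0 \neq 0$.

Next consider the equation $Z'' + \gamma Z/(1+r^2) = 0$ in the slit plane $\mathbb{C} \setminus \{it : t \in \mathbb{R}, \, |t| \geq 1\}$. It has a regular singular point at infinity. Hence there are solutions $Z_\pm$, depending continuously on $\gamma > 1/4$, with $Z_\pm = (-r)^{1/2 \pm i\tau}(1 + O(r^{-2}))$ at infinity in the left half-plane. Since $Z_- = \bar{Z}_+$ on the real axis, in the right half-plane we have
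\begin{align*}
	Z_+ \sim a_1 r^{1/2 + i\tau} + a_2 r^{1/2 - i\tau}, \qquad Z_- \sim \bar{a}_2 r^{1/2 + i\tau} + \bar{a}_1 r^{1/2 - i\tau}.
\end{align*}
These expansions can be differentiated. Comparing the Wronskians at $\pm\infty$ gives $|a_2|^2 - |a_1|^2 = 1$. Using the values of $a_1$ and $a_2$ at $\gamma = 2$, we define
\begin{align*}
	W_*(\sigma) = -2i\tau_* \left[ (a_1 d_0 + \bar{a}_2 \bar{d}_0 \sigma^{-1}) d_- - (a_2 d_0 \sigma + \bar{a}_1 \bar{d}_0) d_+ \right].
\end{align*}

\begin{lemma} Consider a sequence of $\eta$-admissible triples with $\eta \to 0$, and parameters $c = c_0 - \zeta$ with $\zeta \to 0$. Suppose that $\arg \zeta$ stays in a compact subset of $(-\pi,0)$, and that $(4\zeta)^{i\tau} \to \sigma$. Then $|f_L|_*$ and $|f_R|_*$ remain bounded, and $W(c) \to W_*(\sigma)$.
\label{lem:limit}
\end{lemma}

\begin{proof} We treat the end layers, the point $y_1$ and the point $0$ in turn. On the rest of $I$ the coefficients of (\ref{ode}) converge uniformly.

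On an end layer $1/(U-c)$ is bounded and $\delta \int |b| \leq 2\eta$. Integrating (\ref{ode}) twice shows that $f_L$ is constant on $I_-$ up to a factor $1 + O(\eta)$. Hence $f_L(-1) \to 0$ and
\begin{align*}
	(pf_L')(-1) = -\int_{I_-} \frac{b}{U-c} f_L \, dy \longrightarrow -1.
\end{align*}
Likewise $(f_R, f_R')(1) \to (0,1)$. The same integration shows that a solution with bounded Cauchy data at $\pm 1$ satisfies $|f| \leq C$ and $|f'| \leq C|\mu_\pm|$ on $I_\pm$. Its norm $|f|_*$ on that layer is therefore bounded.

Near $y_1$, let $y'$ be the point where $U = \Ree c$, and let $\nu' = b(y')/U'(y')$, so that $\nu' \to \nu$. We take
\begin{align*}
	Q = \nu' \log(U-c) + \int_{y_1}^y \frac{b - \nu' U'}{U-c} \, dy.
\end{align*}
The integrand is $O(|y-y'|^{-1/2})$, and $\Imm c > 0$, so $Q \to Q_*$ in $L^2$. The coefficients of (\ref{system}) thus converge in $L^1$. Solutions with convergent Cauchy data on one side of $y_1$ consequently converge across it, and their derivatives are bounded in $L^2$.

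Near $0$ we use the variable $x = \int_{y_0}^y dy/p$ and put $\xi = 2\zeta/(p^2 U'')(y_0)$. Then $\xi/\zeta \to 4$, so $\xi^{i\tau} \to \sigma$. With $\langle x \rangle = (x^2 + |\xi|)^{1/2}$, the restriction on $\arg \zeta$ gives $|x^2 + \xi| \geq C^{-1} \langle x \rangle^2$. On a small fixed interval $|x| \leq x_1$, Taylor's formula turns (\ref{ode}) into
\begin{align*}
	f_{xx} + \left( \frac{\gamma}{x^2 + \xi} + \mathcal{R} \right) f = 0, \qquad |\mathcal{R}| \leq C |x|^{1/2} \langle x \rangle^{-2}.
\end{align*}
Moreover $\mathcal{R} \to 0$ at each $x \neq 0$. The equation without $\mathcal{R}$ has the solutions
\begin{align*}
	g_\pm(x) = \xi^{1/4 \pm i\tau/2} Z_\pm(x/\sqrt{\xi}),
\end{align*}
whose Wronskian is $2i\tau$, and which satisfy $|g_\pm| \leq C \langle x \rangle^{1/2}$ and $|g_\pm'| \leq C \langle x \rangle^{-1/2}$. Together with their derivatives, they converge to $e_\pm$ for $x < 0$. For $x > 0$ we have
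\begin{align*}
	g_+ \to a_1 e_+ + a_2 \sigma e_-, \qquad g_- \to \bar{a}_2 \sigma^{-1} e_+ + \bar{a}_1 e_-.
\end{align*}
Now write $(f,f_x) = \alpha_+ (g_+, g_+') + \alpha_- (g_-, g_-')$. The pair $(\alpha_+, \alpha_-)$ solves a linear system whose coefficients are $O(|\mathcal{R}| \langle x \rangle) = O(|x|^{-1/2})$. By dominated convergence these coefficients tend to zero in $L^1$, so $\alpha_\pm$ are constant in the limit. This bounds $|f|_*$ near $0$ in terms of the Cauchy data on either side. It also shows that, for small $y > 0$,
\begin{align*}
	f_L \to (a_1 d_0 + \bar{a}_2 \bar{d}_0 \sigma^{-1}) e_+ + (a_2 d_0 \sigma + \bar{a}_1 \bar{d}_0) e_-,
\end{align*}
along with its derivative. At such points $f_R \to f_R^*$ and $e_+ e_-' - e_+' e_- = -2i\tau_*$, so $W(c) \to W_*(\sigma)$.
\end{proof}

The next lemma is where the sign of $b_*(y_1)$ is used.

\begin{lemma} For small $\nu > 0$, the function $W_*$ is not identically zero, and it has a zero with $1 < |\sigma| < e^{\pi \tau_*}$.
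\label{lem:zero}
\end{lemma}

\begin{proof} The flux $\Imm (f' \bar{f})$ of $f = f_R^*$ is constant on each side of $y_1$. It vanishes on the right, and equals $\tau_* (|d_+|^2 - |d_-|^2)$ on the left. It can be written as $\Imm (f^{[1]} \bar{f}) - |f|^2 \Imm Q_*$. The first term is continuous, while $\Imm Q_*$ jumps from $0$ to $-\pi\nu$ at $y_1$. Therefore
\begin{align*}
	\tau_* (|d_-|^2 - |d_+|^2) = \pi \nu |f_R^*(y_1)|^2.
\end{align*}
When $\nu = 0$ we have $f_R^* = y-1$ on $[1/2,1]$, so $f_R^*(y_1) \neq 0$ and $|d_+| = |d_-| \neq 0$. By continuity in $\nu$, the ratio $|d_-/d_+|$ exceeds $1$ for small $\nu > 0$, and it tends to $1$ as $\nu \to 0$.

The zeros of $W_*$ are the solutions of
\begin{align*}
	\sigma \, \frac{a_2 d_0 \sigma + \bar{a}_1 \bar{d}_0}{a_1 d_0 \sigma + \bar{a}_2 \bar{d}_0} = \frac{d_-}{d_+}.
\end{align*}
Since $|a_1| < |a_2|$, the left-hand side is a Blaschke product of degree two, and it does not depend on $\nu$. The solutions thus lie outside the unit circle, and approach it as $\nu \to 0$.
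\end{proof}

We are now ready to include the perturbation $\mathfrak{r}_c$.

\begin{proof}[Proof of Proposition \ref{prop:ode}] By complex conjugation it is enough to treat $\Imm c > 0$. Fix $\nu$ as in Lemma \ref{lem:zero}. Since $|(4\zeta)^{i\tau_*}| = e^{-\tau_* \arg \zeta}$, there is a closed disc $\mathbb{D}$ in the open lower half-plane such that $W_*((4\zeta)^{i\tau_*})$ vanishes at its center but not on its boundary. Define
\begin{align*}
	\mathbb{D}_n = c_0 - e^{-2\pi n/\tau} \mathbb{D}.
\end{align*}
Multiplying $\zeta$ by $e^{-2\pi n/\tau}$ does not change $(4\zeta)^{i\tau}$. Lemma \ref{lem:limit} therefore gives
\begin{align*}
	W(c_0 - e^{-2\pi n/\tau} \zeta) \to W_*((4\zeta)^{i\tau_*})
\end{align*}
uniformly on $\mathbb{D}$, as $(\eta, 1/n) \to (0,0)$. Using Rouch\'e's theorem, we find $\eta_1$, $n_1$ and $C_1$ such that, for all $\eta_1$-admissible triples and all $n \geq n_1$, the function $W$ has a zero in $\mathbb{D}_n$ and
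\begin{align*}
	|W|^{-1} |f_L|_* |f_R|_* \leq C_1 \quad \text{on } \partial \mathbb{D}_n.
\end{align*}

Suppose $c \in \partial \mathbb{D}_n$ and $\mathfrak{a}_c[f,g] = \mathfrak{l}(g)$ for all $g$, where $|\mathfrak{l}(g)| \leq |g|_*$. Let $y_-$ be the left endpoint of $I$. By duality we can write $\mathfrak{l}(g) = l_0 \bar{g}(y_-) + \int l_1 \bar{g}'$, with $|l_0| \leq 1$ and $\|l_1\|_{L^\infty} \leq 2$. The Green's function formula reads
\begin{align*}
	-W f(y) = f_R(y) \left( l_0 f_L(y_-) + \int_{y_-}^y l_1 f_L' \right) + f_L(y) \int_y^{1+\delta} l_1 f_R',
\end{align*}
and hence $|f|_* \leq 10 C_1$. If $\eta_0 \leq \eta_1$ and $10 C_1 \eta_0 < 1$, it follows that $\mathfrak{a}_c + \vartheta \mathfrak{r}_c$ has trivial kernel for all $c \in \partial \mathbb{D}_n$ and $\vartheta \in [0,1]$.

For small $\eta_0$, each of these forms is the sum of a coercive form and a compact one. They thus define Fredholm operators $H^1(I) \to H^1(I)^*$ of index zero, which are holomorphic in $c$ near $\mathbb{D}_n$ when $n$ is large. We apply the operator Rouch\'e theorem \cite{GS71}: along a continuous path of holomorphic Fredholm families that are invertible on the boundary of a disc, the number of points of noninvertibility in the disc, counted with multiplicity, is constant. This number is positive at $\vartheta = 0$, hence also at $\vartheta = 1$.
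\end{proof}


\section{Reduction to a thin ring}
\label{sec:reduce}
We next reduce the form $M_z$ to a problem for one Fourier coefficient on a short interval of levels. The vorticity will change abruptly in this interval, so it is important that the estimates involve only two derivatives of $\psi$.

Fix an integer $k \geq 1$, a compact interval $K_* \subset (m,0)$, and a cutoff $\chi_*$ supported in the interior of $K_*$. Let $J$ be a compact interval on which $\chi_* = 1$. We assume that
\begin{align}
	\rho + \rho^{-1} + |D^2 \psi| + T \leq C_0 \quad \text{on } \psi^{-1}(K_*). \label{geom}
\end{align}
In this section, constants depend only on $C_0$, $k$, $K_*$, $\chi_*$ and $D$, and not on $J$.

Gronwall's inequality for the flow of $\bu$ shows that $(h,\theta)$ are bi-Lipschitz coordinates on $\psi^{-1}(K_*)$. Thus for $\phi \in H$ and $h,h' \in K_*$ we have
\begin{align}
	\|\phi(h,\cdot)\|_{L^2(d\theta)} \leq C\|\phi\|, \qquad \|\phi(h,\cdot) - \phi(h',\cdot)\|_{L^2(d\theta)} \leq C|h-h'|^{1/2} \|\phi\|. \label{trace}
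\end{align}
We will also use the weaker norm
\begin{align*}
	\|\phi\|_J = \sup_{h \in K_*} \|\phi(h,\cdot)\|_{L^2(d\theta)} + \|\phi\|_{H^1(D \setminus \psi^{-1}(J))}.
\end{align*}

With $S = 2\pi k/z$ we have $k\Omega/(k\Omega - z) = 1 - T/(T-S)$. Accordingly, we define $R_z$ by
\begin{align}
	M_z[\phi,\varphi] = \int_D \nabla \phi \cdot \nabla \bar{\varphi} \, dx - \int_J \frac{F'T^2}{T-S} \phi_k \bar{\varphi}_k \, dh + R_z[\phi,\varphi]. \label{split}
\end{align}

\begin{prop} Assume (\ref{geom}), and suppose that
\begin{align}
	|R_z[\phi,\varphi]| \leq \tfrac12 \|\phi\| \|\varphi\|, \qquad |R_z[\phi,\varphi]| \leq C_0 \|\phi\|_J \|\varphi\|_J \label{Rbound}
\end{align}
for all $\phi, \varphi \in H$ and all $z$ in an open subset of $\mathbb{C} \setminus \mathbb{R}$. Then there are forms $\mathfrak{q}_z$ on $H^1(J)$, holomorphic on this set, with $|\mathfrak{q}_z[f,g]| \leq C|f|_* |g|_*$ and the following property. If the form
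\begin{align}
	\int_J \left( \frac{T^2}{N} f' \bar{g}' - \frac{F'T^2}{T-S} f \bar{g} \right) dh + \mathfrak{q}_z[f,g] \label{reduced}
\end{align}
has a nontrivial kernel, then so does $M_z$.
\label{prop:reduce}
\end{prop}

\begin{proof} Extend $f \in H^1(J)$ continuously by a constant on each side of $J$, and let
\begin{align*}
	Ef = f(h) \, \mathsf{e}, \qquad \mathsf{e} = \chi_*(h) \frac{T}{N} \rho^2 e^{ik\theta}.
\end{align*}
The function $\mathsf{e}$ has a controlled Lipschitz norm, by (\ref{geom}). Because $\oint \rho^2 \, dt = N$, we have $(Ef)_k = f$ on $J$. Thus $H$ is the direct sum of the range of $E$ and the closed subspace
\begin{align*}
	H_J = \{\phi \in H : \phi_k = 0 \text{ on } J\}.
\end{align*}
We also have $\|Ef\|_J + \|\nabla Ef\|_{L^1} \leq C|f|_*$.

The vector field $\bX = \rho^2 \nabla \psi$ has the form $\partial_h + \upsilon \, \partial_\theta$, with $\upsilon$ bounded. Its divergence is bounded and equals $T'/T + \partial_\theta \upsilon$, so $\partial_\theta \upsilon$ is bounded as well. Integrating by parts in $\theta$, we obtain
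\begin{align*}
	|(\bX \varphi)_k(h) - \varphi_k'(h)| \leq C \|\varphi(h,\cdot)\|_{L^2(d\theta)}
\end{align*}
for almost every $h \in J$. The weight in $\mathsf{e}$ was chosen so that
\begin{align*}
	\int_D \nabla Ef \cdot \nabla \bar{\varphi} \, dx = \int_J \frac{T^2}{N} f' \, \overline{(\bX \varphi)_k} \, dh + \int_D f \, \nabla \mathsf{e} \cdot \nabla \bar{\varphi} \, dx.
\end{align*}
Combining these gives
\begin{align}
	\left| \int_D \nabla Ef \cdot \nabla \bar{\varphi} \, dx - \int_J \frac{T^2}{N} f' \bar{\varphi}_k' \, dh \right| \leq C|f|_* \left( \|\varphi\|_J + \|\nabla \varphi\|_{L^1} \right). \label{cross}
\end{align}

It follows from (\ref{trace}), (\ref{split}), (\ref{Rbound}) and (\ref{cross}) that $M_z[Ef,Eg]$ equals the integral in (\ref{reduced}) up to an error $O(|f|_* |g|_*)$. It also follows that
\begin{align*}
	|M_z[Ef,\varphi]| + |M_z[\varphi,Ef]| \leq C|f|_* \|\varphi\| \quad \text{for } \varphi \in H_J.
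\end{align*}
On $H_J$ we have $\Ree M_z[\varphi,\varphi] \geq \frac12 \|\varphi\|^2$. By the Lax--Milgram theorem there is a unique $\phi_f \in H_J$ such that $M_z[Ef + \phi_f, \cdot]$ vanishes on $H_J$. It is holomorphic in $z$ and satisfies $\|\phi_f\| \leq C|f|_*$. We define $\mathfrak{q}_z$ by requiring (\ref{reduced}) to equal $M_z[Ef + \phi_f, Eg]$. This form has the stated bound. If $f$ is in the kernel of (\ref{reduced}), then $Ef + \phi_f$ is in the kernel of $M_z$.
\end{proof}


\section{The background flow}
\label{sec:background}
In this section we construct the flow into which the ring will be inserted. Let $m_0 = \min \psi_0$, and let $\Lambda$ be the first Dirichlet eigenvalue of $D$. For an interval $K = [h_1,0]$ with $m_0 < h_1 < 0$, let $\mathcal{G}_K$ be the Banach space of functions
\begin{align*}
	G(h) = \mu h + G_1(h),
\end{align*}
where $\mu \in \mathbb{R}$ and $G_1 \in L^4(K)$ is extended by zero, with norm $|\mu| + \|G_1\|_{L^4}$. We call $G$ smooth if it is smooth on $(-\infty,0]$.

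We need the shape of the streamlines to depend continuously on $G$ in this weak norm. To prove this we take the streamlines as unknowns, as is done for water waves with rough vorticity \cite{CS11}, and use extra regularity along them, as for vortex patches \cite{Ch93}.

\begin{lemma} For $G$ in a small ball $\mathcal{B}_K \subset \mathcal{G}_K$ about $0$, there is a solution $\psi^G \in W^{2,4}(D)$ of $\Delta \psi = 1 + G(\psi)$, vanishing on $\partial D$, with the following properties.
\begin{enumerate}
	\item It depends continuously on $G$ in $C^1(\bar{D})$, and in $C^4$ near the minimum point of $\psi_0$. If $G$ is smooth, then $\psi^G$ is a single cell.
	\item The quantities $\rho$, $\rho^{-1}$, $\rho_\ell$ and $\kappa$ are bounded on $\{\psi^G \in K\}$, uniformly in $G$.
	\item For any polynomial $\Pi$, the function $h \mapsto \oint_{\Gamma_h} \Pi(\kappa,\rho,\rho_\ell) \, d\ell$ depends smoothly on $G$ as an element of $C^{1/2}(K)$.
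\end{enumerate}
\label{lem:ift}
\end{lemma}

\begin{proof} Let $B = \np \psi_0 \cdot \nabla$, and define
\begin{align*}
	\mathcal{X} = \{v \in W^{2,4} : v|_{\partial D} = 0, \ Bv \in W^{2,4}\}, \qquad \mathcal{Y} = \{f \in L^4 : Bf \in L^4\}.
\end{align*}
The flow of $B$ preserves $\bar{D}$. Applying the $W^{2,4}$ estimate to difference quotients along this flow shows that $\Delta : \mathcal{X} \to \mathcal{Y}$ is an isomorphism. For $v \in \mathcal{X}$, the functions $v$, $\nabla v$ and $B\nabla v$ belong to $C^{1/2}(\bar{D})$, and $D^2 v \in \mathcal{Y}$.

Let $\chi$ be a smooth function that vanishes near the minimum point of $\psi_0$ and equals $1$ on a neighborhood of $\{\psi_0 \in K\}$. For small $v \in \mathcal{X}$, the map
\begin{align*}
	\Phi = \id - \chi v \frac{\nabla \psi_0}{|\nabla \psi_0|^2}
\end{align*}
is a $C^1$ diffeomorphism of $\bar{D}$ that fixes $\partial D$. We define $\psi$ by $\psi \circ \Phi = \psi_0 + (1-\chi)v$. Then $G_1(\psi) \circ \Phi = G_1(\psi_0)$, so the equation to be solved is
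\begin{align*}
	\mathcal{E}(v,G) := (\Delta \psi) \circ \Phi - 1 - \mu \big( \psi_0 + (1-\chi)v \big) - G_1(\psi_0) = 0.
\end{align*}
The first term is affine in $D^2 v$, with coefficients that are smooth functions of $(x,v,\nabla v)$. The last term is linear in $G_1$ and is annihilated by $B$. Hence $\mathcal{E}$ is a smooth map from a neighborhood of $0$ in $\mathcal{X} \times \mathcal{G}_K$ to $\mathcal{Y}$. To first order we have $\psi = \psi_0 + v$, and $\Delta \psi_0$ is constant, so $\partial_v \mathcal{E}(0,0) = \Delta$. The implicit function theorem now gives $v$ as a smooth function of $G$.

Near the minimum point $\psi$ solves $\Delta \psi = 1 + \mu \psi$, so the first claim follows from elliptic regularity. For $h \in K$, the curve $\Gamma_h$ is the image under $\Phi$ of $\{\psi_0 = h\}$. After composing with $\Phi$, and with $t$ the travel time for $\psi_0$, we have
\begin{align*}
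	d\ell = |B\Phi| \, dt, \qquad \kappa = \frac{B\Phi \wedge B^2 \Phi}{|B\Phi|^3}, \qquad \rho = \frac{1}{|(D\Phi)^{-t} \nabla \psi_0|}, \qquad \rho_\ell = \frac{B\rho}{|B\Phi|}.
\end{align*}
These are smooth functions of $(x,v,\nabla v, B\nabla v)$, which proves the other two claims.
\end{proof}

If $G$ is smooth and $s$ is small, the Dirichlet problem for $\Delta \psi = 1 + sG(\psi)$ has a unique solution near $\psi_0$. Thus $\psi^{sG}$ does not depend on the choice of $K$, and it is a smooth family in $s$. We use the same superscript for the associated functions $T$ and $\beta$, and write $\id$ for the function $G(h) = h$.

The next lemma is the only place where we use the assumption that $D$ is not a disc.

\begin{lemma} There are a level $h_0 \in (m_0,0)$ and an integer $n_0 \geq 0$ such that
\begin{align*}
	\Theta(G,h) := \left. \frac{\partial^{n_0}}{\partial s^{n_0}} \right|_{s=0} \beta^{sG}(h)
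\end{align*}
satisfies $\Theta(\id,h_0) \neq 0$.
\label{lem:beta}
\end{lemma}

\begin{proof} For $s > -\Lambda$, let $\psi_s$ solve the Dirichlet problem for $\Delta \psi = 1 + s\psi$, and let $\beta_s(h)$ be given by (\ref{beta}). The function $\psi_s(x)$ is holomorphic in $s$. It therefore solves an elliptic equation with analytic coefficients in the variables $(\Ree s, \Imm s, x)$, and is jointly real-analytic for $x \in D$. Hence $\beta_s(h)$ is real-analytic on the open set
\begin{align*}
	\{(s,h) : s > -\Lambda, \ h < 0, \text{ and $\psi_s$ has no critical value in $[h,0]$}\}.
\end{align*}
This set is connected, by the Hopf lemma. If the conclusion were false, $\beta_s(h)$ would vanish on all of it. By continuity, $\beta_s(0)$ would then vanish for every $s$.

To see that this is impossible we let $s \to \infty$. The function $w = 1 + s\psi_s$ solves $\Delta w = sw$ and equals $1$ on $\partial D$. Choose $r_0$ so that every boundary point has interior and exterior tangent discs of radius $r_0$. Comparison with the radial solutions inside and outside these discs gives, in terms of modified Bessel functions,
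\begin{align*}
	\frac{I_1}{I_0}(r_0 \sqrt{s}) \leq \frac{|\nabla w|}{\sqrt{s}} \leq \frac{K_1}{K_0}(r_0 \sqrt{s}) \quad \text{on } \partial D.
\end{align*}
Both bounds tend to $1$, so $\rho/\sqrt{s} \to 1$ uniformly on $\partial D$. Consequently $\varpi \rho \to 2\bar{\kappa}$, where $\bar{\kappa}$ is the average of the curvature of $\partial D$. Discarding the nonnegative term $4\rho \rho_\ell^2$ in $P$, we find that
\begin{align*}
	\liminf_{s \to \infty} s^{-3/2} \beta_s(0) \geq 4 \oint_{\partial D} (\kappa - \bar{\kappa})(\kappa - 3\bar{\kappa}) \, d\ell = 4 \oint_{\partial D} (\kappa - \bar{\kappa})^2 \, d\ell.
\end{align*}
This is positive because $D$ is not a disc.
\end{proof}

By Lemma \ref{lem:ift}, $\Theta$ is continuous on $\mathcal{G}_K \times K$ for every $K$. This allows us to modify $G$ on short intervals without losing the condition $\beta \neq 0$.

\begin{prop} There are an interval $K$, a smooth $G \in \mathcal{B}_K$ as small as we please, a level $h_*$ and an integer $k \geq 1$ such that the flow $\psi^G$, with $F = 1+G$ and $z_* = k\Omega(h_*)$, has the following properties.
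\begin{enumerate}
	\item[(a)] $\beta(h_*) \neq 0$.
	\item[(b)] There is a finite union $V$ of disjoint closed intervals in the interior of $K$, on which $F' = 0$ and $T' \neq 0$. Every level $h \in [m,0]$ with $z_* \in \Omega(h)\mathbb{Z}$ lies in the interior of $V$.
	\item[(c)] $|F'| \leq \Lambda/4$, and for all $h \in [m,0]$ and $j \neq 0$,
	\begin{align}
		\|\bu\|_{L^\infty}^2 |F'(h)| \leq \tfrac18 |j\Omega(h)| \, |j\Omega(h) - z_*|. \label{small}
	\end{align}
\end{enumerate}
\label{prop:background}
\end{prop}

\begin{proof} We use the following flattening procedure. Given a smooth $G_0$ and a finite set $\Sigma \subset (m_0,0)$, enlarge $K$ so that its interior contains $\Sigma$. For small $\alpha > 0$, put
\begin{align*}
	G_\alpha(h) = G_0(h) - \sum_{h' \in \Sigma} \chi\left( \frac{h-h'}{\alpha} \right) \big( G_0(h) - G_0(h') \big),
\end{align*}
where $\chi$ equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Then $G_\alpha' = 0$ on $V := \Sigma + [-\alpha,\alpha]$, and
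\begin{align}
	\|G_\alpha - G_0\|_{L^\infty} = O(\alpha), \qquad \|G_\alpha - G_0\|_{L^4} = O(\alpha^{5/4}). \label{flat}
\end{align}
We will take $G = sG_\alpha$, fixing $\alpha$ first and then choosing $s > 0$ small. If $\Theta(G_0,h_*) \neq 0$, then $\Theta(G_\alpha,h_*) \neq 0$ for small $\alpha$, and so (a) holds for all small $s > 0$. We also have $|F'| \leq Cs$. The period function $T_0$ of $\psi_0$ is analytic on $(m_0,0)$, and we distinguish two cases.

First suppose that $T_0$ is not constant. We take $G_0 = \id$ and $k = 1$. Close to $h_0$ there is an interval on which $T_0'$ and $\Theta(\id,\cdot)$ do not vanish. By Sard's theorem it contains a level $h_*$ such that each of the numbers $jT_0(h_*)$, $j \geq 1$, is a regular value of $T_0$ and differs from $T_0(m_0)$ and $T_0(0)$. Let $\Sigma$ be the finite set on which $T_0$ takes one of these values, and choose $\alpha$ so small that $T_0' \neq 0$ on $V$. For small $s$ we then have $T' \neq 0$ on $V$. Outside the interior of $V$ we have $|j\Omega - z_*| \geq C^{-1}|j|$, with $C$ independent of $s$. This gives (b) and (c).

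Now suppose that $T_0$ is constant. For smooth $G$ we can write $T^{sG} = T_0 + sY_G + O(s^2)$ in $C^1$, where $Y_G$ is extended smoothly to the left of $m_0$. Since $T$ is the derivative of the area enclosed by $\Gamma_h$, we have
\begin{align*}
	Y_G(h) = -\frac{d}{dh} \oint_{\psi_0 = h} \Delta^{-1} [G(\psi_0)] \, dt.
\end{align*}
For $G$ supported in $K$ we claim that
\begin{align}
	\sup_{[m_0,0]} |Y_G| \leq C\|G\|_{L^4}, \qquad \sup_K |Y_G' + NG| \leq C\|G\|_{L^4}, \label{Y}
\end{align}
where $N$ refers to $\psi_0$. The first bound holds because $\|G\|_{L^4}$ controls $\Delta^{-1}[G(\psi_0)]$ in $C^1(\bar{D})$, and in every $C^n$ near the minimum point, where that function is harmonic. The second follows by differentiating $T' = N\varpi - (1+sG)N$ at $s = 0$ and using Lemma \ref{lem:ift}.

By (\ref{Y}), a narrow bump $G$ of height one at $h_0$ has $Y_G'(h_0) \neq 0$. Adding a small multiple of it to $\id$, we obtain $G_0$ with $\Theta(G_0,h_0) \neq 0$ and $Y_{G_0}'(h_0) \neq 0$. Choose $h_*$ near $h_0$, retaining these two properties, so that $Y_{G_0}(h_*)$ is a regular value of $Y_{G_0}$ that is not taken at $m_0$ or $0$. Let $\Sigma$ be the finite set on which this value is taken.

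Outside the interior of $V$ we have $|Y_{G_0} - Y_{G_0}(h_*)| \geq C^{-1}\alpha$. By (\ref{flat}) and (\ref{Y}), replacing $G_0$ by $G_\alpha$ changes $Y$ by $O(\alpha^{5/4})$, and changes $Y'$ on $K$ by $O(\alpha)$. We can therefore fix $\alpha$ so that, for all small $s > 0$, we have $T' \neq 0$ on $V$ and
\begin{align*}
	|\Omega(h) - \Omega(h_*)| \geq C^{-1}s \quad \text{outside the interior of } V.
\end{align*}
For $j = k$ the right-hand side of (\ref{small}) is then at least $C^{-1}k^2 s$ on that set, while the left-hand side is at most $Cs$. Hence we can fix $k$, independently of $s$, so that (\ref{small}) holds for $j = k$. For small $s$ and $j \neq k$ we have $|j\Omega - z_*| \geq \Omega/2$ everywhere. This gives (b) and the remaining cases of (c).
\end{proof}


\section{Proof of the main theorem}
We now insert the profile of Section \ref{sec:ode} into the flow of Proposition \ref{prop:background}. Let $\nu$ and $\eta_0$ be as in Proposition \ref{prop:ode}. In terms of the background flow, whose vorticity function we now call $F_*$, we define
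\begin{align*}
	\beta_* = \beta(h_*), \qquad N_* = N(h_*), \qquad p_* = \frac{T(h_*)^2}{N_*}, \qquad a_* = \varpi(h_*) - F_*(h_*).
\end{align*}
The level $h_*$ lies in the interior of $V$, so $F_*$ is constant near $h_*$, and $a_* = T'(h_*)/N_* \neq 0$. Fix a compact interval $K_*$ in the interior of $K$, centered at $h_*$, and a cutoff $\chi_*$ equal to $1$ near $h_*$. Constants below may depend on all of these choices, but not on the small parameter $\eps$ unless this is indicated.

Set $y = (h-h_*)/\eps$ and $\delta = \eps^2$, and let $J$ be the interval of levels with $y \in I$. Let $\chi_\delta$ be a smooth function that equals $1$ on $[-1,1]$, vanishes outside $I$, and is monotone on each end layer. Let $g$ be a fixed smooth function on $[-2,2]$ with $g(0) = 0$ and $g' = \beta_* b_*/N_*$ on $[-1,1]$. For $|a - a_*| \leq 1$, consider the vorticity function
\begin{align*}
	F_{\eps,a}(h) = F_*(h) + \chi_\delta(y) \big( a + \eps g(y) \big).
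\end{align*}
It differs from $F_*$ by $O(\eps^{1/4})$ in $L^4$, so Lemma \ref{lem:ift} provides a corresponding single cell. For this flow, (\ref{period}) gives
\begin{align*}
	T'(h_*)/N(h_*) = a_* - a + o(1)
\end{align*}
as $\eps \to 0$, uniformly in $a$, and the left-hand side is continuous in $a$. We can thus choose $a = a_\eps \to a_*$ so that $T'(h_*) = 0$.

Let $\psi_\eps$ be the resulting flow and $F_\eps$ its vorticity function. Let $T_\eps$ be the period of its streamline at level $h_*$, and put $z_\eps = 2\pi k/T_\eps$, so that $z_\eps \to z_*$. For $\psi \in \mathcal{S}$ near $\psi_\eps$ we define functions of $y \in I$ by
\begin{align}
	p = \frac{T^2}{p_* N}, \qquad U = \frac{T - T_\eps}{\eps^2 \beta_*}, \qquad b = \frac{F'T^2}{p_* \beta_*}, \label{triple}
\end{align}
where $T$, $N$ and $F$ are those of $\psi$, evaluated at $h_* + \eps y$.

\begin{lemma} For small $\eps$, the triple (\ref{triple}) is $\eta_0$-admissible for all $\psi$ in a neighborhood of $\psi_\eps$ in $\mathcal{S}$.
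\label{lem:adm}
\end{lemma}

\begin{proof} Admissibility is an open condition, so it suffices to consider $\psi_\eps$. By Lemma \ref{lem:ift}, the functions $T$ and $N$, and the coefficients of the quadratic polynomial $P(h,\cdot)$, converge in $C^{1/2}(K)$ to those of the background flow. As functions of $y \in I$ they therefore converge in $C^{1/2}$ to their background values at $h_*$. In particular $p \to 1$.

On $[-1,1]$ we have $F_\eps' = \beta_* b_*/N_*$, and $F_\eps$ converges in $C^{1/2}$ to the constant $F_*(h_*) + a_*$. Hence $b \to b_*$, and (\ref{period}) gives
\begin{align*}
	U'' = T''/\beta_* \longrightarrow 1 - b_* = U_*''
\end{align*}
in $C^{1/2}$. Since $U(0) = U'(0) = 0$, the first condition of admissibility follows.

Each end layer has width $\eps^3$ in the variable $h$, and $T'$ is bounded. So $U$ varies by $O(\eps)$ on each layer. Across a layer, $F_\eps$ changes by $\mp a_* + o(1)$, with total variation $|a_*| + o(1)$. It follows that
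\begin{align*}
	\mu_\pm = \mp \frac{N_* a_*}{\eps \beta_*}(1 + o(1)), \qquad \int_{I_\pm} |b| \, dy = |\mu_\pm|(1 + o(1)).
\end{align*}
Thus $|\mu_\pm| \to \infty$ and $\delta |\mu_\pm| \to 0$, which gives the second condition.
\end{proof}

It remains to control the other streamlines and the other Fourier modes.

\begin{lemma} There is a constant $C_0$ with the following property. For each small $\eps$, the bounds (\ref{geom}) and (\ref{Rbound}) hold for all $\psi$ in a neighborhood of $\psi_\eps$ and all nonreal $z$ in a neighborhood of $z_\eps$.
\label{lem:R}
\end{lemma}

\begin{proof} In the frame formed by the tangent and normal to a streamline, the entries of $D^2 \psi$ are, up to sign, $\kappa/\rho$, $\rho_\ell/\rho^2$ and $F - \kappa/\rho$. Since $F_\eps$ is uniformly bounded, (\ref{geom}) follows from Lemma \ref{lem:ift}. To estimate $R_z$, we divide the levels in (\ref{form}) into three sets. The neighborhoods of $\psi_\eps$ and $z_\eps$ will be shrunk as needed, depending on $\eps$.

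First consider the levels outside $V$, where $F_\eps = F_*$. For the background flow we have $|j\Omega - z_*| \geq C^{-1}|j|$ there. By Lemma \ref{lem:ift}, the frequency and velocity of $\psi_\eps$ converge uniformly to those of the background flow. The lower bound therefore persists for $\psi$ and $z$, and so does (\ref{small}), with $\frac14$ in place of $\frac18$. Hence
\begin{align*}
	\left| F' \frac{j\Omega}{j\Omega - z} \right| \leq \min \left\{ C, \frac{(j\Omega)^2}{4\|\bu\|_{L^\infty}^2} \right\}.
\end{align*}
Moreover,
\begin{align*}
	\sum_j \int_m^0 (j\Omega)^2 |\phi_j|^2 \, T \, dh = \|\bu \cdot \nabla \phi\|_{L^2}^2 \leq \|\bu\|_{L^\infty}^2 \|\phi\|^2.
\end{align*}
The contribution of these levels is thus bounded by $\frac14 \|\phi\| \|\varphi\|$. It is also bounded by $C\|\phi\|_{L^2} \|\varphi\|_{L^2} \leq C\|\phi\|_J \|\varphi\|_J$.

Next, the contribution of $J$ is $\int_J F' \, \Xi \, dh$, where
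\begin{align*}
	\Xi(h) = T \Big( \phi_k \bar{\varphi}_k + \sum_{j \neq k} \frac{j\Omega}{j\Omega - z} \phi_j \bar{\varphi}_j \Big).
\end{align*}
On $J$ the ratio $z/\Omega$ is close to $k$, and $\Omega'$ is bounded. The multipliers in this sum are therefore bounded and Lipschitz, uniformly in $j$. Using (\ref{trace}), we see that $|\Xi| \leq C\|\phi\|_J \|\varphi\|_J$, and that the oscillation of $\Xi$ on $J$ is at most $C\eps^{1/2} \|\phi\| \|\varphi\|$. Since $\int_J F_\eps' \, dh = 0$, we may assume that $|\int_J F' \, dh| \leq \eps$ and $\int_J |F'| \, dh \leq C$. Thus
\begin{align}
	\left| \int_J F' \, \Xi \, dh \right| \leq C \min \left\{ \|\phi\|_J \|\varphi\|_J, \ \eps^{1/2} \|\phi\| \|\varphi\| \right\}. \label{ring}
\end{align}

Finally consider the closure $V'$ of $V \setminus J$, which is a finite union of intervals. On $V'$ we have $F_\eps' = 0$. The flow $\psi_\eps$ also satisfies $T' \neq 0$ there, by (\ref{period}) and Lemma \ref{lem:ift}. At the endpoints of these intervals it satisfies $j\Omega \neq z_\eps$ for all $j$. For the endpoints of $V$ this follows from Proposition \ref{prop:background}(b), and for those of $J$ it follows from $U_*(\pm 1) \neq 0$. The Plemelj--Privalov estimate for Cauchy integrals then gives
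\begin{align*}
	\left| \int_{V'} \frac{f(h)}{j\Omega(h) - z} \, dh \right| \leq C_\eps \|f\|_{C^{1/2}(V')},
\end{align*}
uniformly for $\psi$ near $\psi_\eps$ and nonreal $z$ near $z_\eps$. We use this, together with the embedding $H^1(V') \subset C^{1/2}(V')$, for the finitely many $j$ with $|j| \min \Omega \leq 2z_*$. For the other $j$ the multipliers are bounded. The contribution of $V'$ is therefore at most
\begin{align*}
	C_\eps \|F'\|_{C^1(V')} \|\phi\|_{H^1(D \setminus \psi^{-1}(J))} \|\varphi\|_{H^1(D \setminus \psi^{-1}(J))}.
\end{align*}
The factor $C_\eps \|F'\|_{C^1(V')}$ tends to zero as $\psi \to \psi_\eps$ in $C^4$. Adding the three contributions gives (\ref{Rbound}).
\end{proof}

We can now complete the proof of Theorem \ref{thm:main}. By Lemma \ref{lem:R}, Proposition \ref{prop:reduce} applies with a constant independent of $\eps$. We substitute
\begin{align*}
	h = h_* + \eps y, \qquad \frac{2\pi k}{z} = S = T_\eps + \eps^2 \beta_* c
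\end{align*}
in (\ref{reduced}) and multiply by $\eps/p_*$. The result is $\mathfrak{a}_c + \mathfrak{r}_c$ for the triple (\ref{triple}), where $\mathfrak{r}_c = (\eps/p_*) \mathfrak{q}_z$. Because $|\cdot|_*$ is scale invariant, we have
\begin{align*}
	|\mathfrak{r}_c[f,g]| \leq C\eps |f|_* |g|_*.
\end{align*}
Fix $\eps$ so small that $C\eps \leq \eta_0$ and Lemmas \ref{lem:adm} and \ref{lem:R} apply.

Let $\mathcal{N}$ be a small open neighborhood of $\psi_\eps$ in $\mathcal{S}$, and let $\psi \in \mathcal{N}$. The level $h_c = h_* + \eps y_0$ is a nondegenerate critical point of $T$. The value $c = c_0$ corresponds to $z = 2\pi k/T(h_c)$, which tends to $z_\eps$ as $\psi \to \psi_\eps$. Hence, if $\mathcal{N}$ is small enough, $\mathfrak{r}_c$ is defined for all nonreal $c$ near $c_0$, and Proposition \ref{prop:ode} applies.

The map $c \mapsto z$ is a M\"obius transformation with real coefficients. We choose the sign in Proposition \ref{prop:ode} so that the images $z_n$ of the $c_n$ lie in the upper half-plane. By Proposition \ref{prop:reduce} and Lemma \ref{lem:disp}, the numbers $\lambda_n = -iz_n$ are eigenvalues of $L_\psi$ with smooth eigenfunctions, and they satisfy (\ref{rate}). From (\ref{triple}) we have $2b/(pU'') = 2NF'/T''$, so (\ref{gamma}) agrees with (\ref{tau}). This proves the first part of the theorem.

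For the second part, the argument leading to (\ref{ring}), with all multipliers replaced by $1$, shows that
\begin{align*}
	\int_D \left( |\nabla \phi|^2 + F_\eps'(\psi_\eps) |\phi|^2 \right) dx \geq \left( \tfrac34 - C\eps^{1/2} \right) \|\phi\|^2.
\end{align*}
Here we have used $|F_\eps'| \leq \Lambda/4$ outside $J$. For small $\eps$ the operator $-\Delta + F_\eps'(\psi_\eps)$ is therefore invertible. Extend $F_\eps$ smoothly to $\mathbb{R}$, and approximate it by polynomials $F$ in $C^6$ on a neighborhood of the range of $\psi_\eps$. The implicit function theorem in $C^{4,1/2}(\bar{D})$ gives solutions of $\Delta \psi = F(\psi)$ that vanish on $\partial D$ and converge to $\psi_\eps$. They are smooth steady flows, so they eventually belong to $\mathcal{N}$. Solutions of an analytic semilinear elliptic equation are analytic in the interior, and up to an analytic boundary on which they vanish \cite{M58}.

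Lastly, $\|\Delta \psi_\eps - 1\|_{L^q} \leq \sup |F_* - 1| + C\eps^{1/q}$, with the supremum taken over the range of $\psi_\eps$. The first term is made small by the choice of $s$ in Proposition \ref{prop:background}, and the second by the choice of $\eps$. Hence $\mathcal{N}$ can be taken arbitrarily close to $\psi_0$ in $W^{2,q}$, and Theorem \ref{thm:main} is proved.


\end{document}
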